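\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\p{\mathfrak{p}}
\def\X{\mathcal{X}}
\def\A{\mathcal{A}}
\def\Par{\mathrm{Par}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\title{Sparse Polynomials with as Many Components\\ as the Degree Allows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge2$ and $\varepsilon>0$. We prove that, for every large $D$, some polynomial in $n$ variables of degree at most $D$, with at most $D^\varepsilon$ monomials, has a smooth zero set with at least $c(n,\varepsilon)D^n$ compact components in the positive orthant. Up to the constant, this is the largest number possible for any polynomial of degree $D$. We also construct systems of $n$ equations of degrees proportional to $D$, with at most $D^\varepsilon$ monomials, whose non-degenerate positive solutions make up a fraction $1-\varepsilon$ of the B\'ezout number. Thus, from two variables on, sparsity of polynomial strength does not lower the order of the bounds of B\'ezout, Harnack and Milnor.
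\end{abstract}

\section{Introduction}

By Descartes' Rule of Signs, a real univariate polynomial has fewer positive roots than monomials. If it has degree $D$ and only $D^\varepsilon$ monomials, a negligible fraction of its roots can be positive. It is natural to expect the same in several variables: a very sparse polynomial should have a much simpler real zero set than a dense one can have. We show that this is false in every dimension greater than one.

We use the notation of \cite{LRW} and \cite{Pe}. An \emph{$m$-nomial} in $n$ variables is a linear combination of $m$ monomials $x^a$, $a\in\R^n$, regarded as a function on the open positive orthant $\R_+^n$. All our examples are ordinary polynomials.

\begin{defn}
We write $P(n,m)$, $P_{comp}(n,m)$ and $P_{non}(n,m)$ for the largest number of components, compact components and non-compact components of the zero set in $\R^n_+$ of a $k$-nomial with $k\le m$. We write $K'(n,m)$ for the largest number of non-degenerate solutions in $\R^n_+$ of $n$ such equations with at most $m$ distinct monomials in total.
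\end{defn}

These numbers are finite by the work of Khovanskii \cite{Kh}. Building on Li, Rojas and Wang \cite{LRW}, Perrucci \cite{Pe} proved that $P(n,4)=3$ and that
\begin{equation}\label{perrucci}
P(n,m)\le (n+1)^{m-1}2^{1+(m-1)(m-2)/2}.
\end{equation}
The bounds of Bihan and Sottile \cite{BS} and of Bihan, Humbert and Tavenas \cite{BHT} are much better when $m-n$ is small. For fixed $n$ they still have the form $2^{(1/2+o(1))m^2}$. In the other direction, Bihan \cite{Bi} and Wang and Wang \cite{WW} showed that $K'(n,m)\ge\binom{m-1}{n}$, which is polynomial in $m$ for fixed $n$. Koiran, Portier and Tavenas \cite{KPT} gave a polynomial bound for the intersection of a sparse plane curve with a curve of low degree, and asked whether one holds for two sparse curves.

There are also the classical bounds in terms of degrees. A square system has at most $\prod\deg f_i$ non-degenerate solutions. A real hypersurface of degree $D$ has at most $D(2D-1)^{n-1}$ components \cite{Mi}; for curves, the sharp bound is Harnack's, of order $D^2$. Our main results say that very sparse polynomials reach these orders.

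\begin{thm}\label{systems}
Let $n\ge2$ and $\varepsilon>0$. There is $c>0$ such that, for every large $D$, there are $f_1,\dots,f_n\in\R[x_1,\dots,x_n]$ with degrees between $cD$ and $D$, with at most $D^\varepsilon$ monomials in total, and with at least
$$(1-\varepsilon)\deg f_1\cdots\deg f_n$$
non-degenerate common zeros in $\R^n_+$.
\end{thm}

\begin{thm}\label{hyper}
Let $n\ge2$ and $\varepsilon>0$. There is $c>0$ such that, for every large $D$, some polynomial in $n$ variables of degree at most $D$, with at most $D^\varepsilon$ monomials, has a smooth zero set with at least $cD^n$ compact components in $\R^n_+$.
\end{thm}

Letting $\varepsilon$ tend slowly to $0$ gives $D^{n-o(1)}$ components with $D^{o(1)}$ monomials. Forgetting the degree gives a weaker statement, which answers the question of \cite{KPT} in the negative.

\begin{cor}\label{super}
For fixed $n\ge2$, the numbers $K'(n,m)$ and $P_{comp}(n,m)$ grow faster than every power of $m$. For fixed $n\ge3$, so does $P_{non}(n,m)$.
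\end{cor}

We start from Frijio's recent counterexample to the $\tau$-conjecture for Newton polygons \cite{Fr}. It writes a univariate polynomial with $N$ positive roots as a sum of $N^{o(1)}$ products of polynomials with $N^{o(1)}$ terms. The direct translation of such an expression into a system needs one unknown for each factor. Our task is to use only one additional unknown. The next theorem does this for all \emph{tame} polynomials, roughly those whose coefficients are given by a network of linear size (Definition \ref{tame}).

\begin{thm}\label{transfer}
For every $\alpha\in(0,1)$ there is $\Lambda\in\N$ with the following property. Fix $b\ge2$. For each $d$, let a bounded number of polynomials $F_v\in\R[t_1,\dots,t_d]$ be given, of degree less than $b$ in each variable, and suppose they form a tame family. Then, for $d$ large, there are polynomials $\ell(t)$ and $B_v(t,y)$ such that:
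\begin{enumerate}
\item the coefficients of $B_v(t,\ell(t))$ are as close as we wish to those of $F_v$;
\item $\ell$ and $B_v$ have degree at most $\Lambda b$ in each $t_i$, and $\deg_yB_v\le\Lambda$;
\item every monomial of $\ell$ and of $B_v$ involves at most $5\alpha d$ of the variables $t_i$.
\end{enumerate}
\end{thm}

The proof has three parts. First, we write a tame polynomial as a sum of products in such a way that different products divide the variables among their factors in independent ways. Second, we replace a third of the factors of each product by powers of the sum of its factors, and all these sums are read from one unknown. Third, we repeat the process. The presence of a given variable then behaves like a critical branching process, which dies out.

The constants $c$ are extremely small, and we obtain no explicit rate in Corollary \ref{super}. We do not improve \eqref{perrucci}, and we do not decide whether $P(2,m)$ grows exponentially.

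Section 2 contains the preliminaries, including what we take from \cite{Fr}. Section 3 deals with tame polynomials. Theorem \ref{transfer} is proved in Section 4, and the remaining statements in Section 5.

\section{Preliminaries}

We put $[d]=\{1,\dots,d\}$. Asymptotic notation refers to $d\to\infty$ with the other parameters fixed, and is uniform over the family of objects considered. Throughout, $h$ is the largest power of $2$ not exceeding $\log d$.

\subsection{Networks and tame polynomials}

A \emph{network} consists of input bits, hidden bits and tables. A \emph{table} is an arbitrary real function of some of the bits, which it is said to read. The network \emph{computes} the function of the input bits obtained by multiplying all tables and summing over the hidden bits. Its \emph{size} is the sum over the tables of the number of bits read. Its \emph{width} is the largest number of bits read by one table. Conditions are imposed by tables with values $0$ and $1$.

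\begin{defn}\label{tame}
A family of polynomials in $t_1,\dots,t_d$, with $d$ varying, is \emph{tame} if there is a constant $\beta$ such that all exponents are less than $2^\beta$, and the coefficient of $t^a$, as a function of the $\beta d$ binary digits of $a=(a_1,\dots,a_d)$, is computed by a network of size $O(d)$ and width $o(d)$.
\end{defn}

Products of boundedly many tame polynomials are tame. For two factors, juxtapose their networks, make their inputs $a'$ and $a''$ hidden, and impose $a_i=a_i'+a_i''$ with one table for each $i$.

\subsection{Previously known results on networks}

The results of this subsection come from \cite{Fr}, where related constructions in work on satisfiability and on limit cycles are also credited. We include two of the proofs because we need bounds on size and width.

\begin{lem}[cf.\ {\cite[Section 2]{Fr}}]\label{square}
The function $a\mapsto(-1)^a4^{-a^2}$ of an integer with $k=O(d)$ binary digits is computed by a network of size $O(d)$ and width $o(d)$.
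\end{lem}

\begin{proof}
Write $a=\sum_{0\le p,q<h}a_{pq}H^{p+hq}$ in base $H=2^{\lceil k/h^2\rceil}$. Put $\phi_p(Z)=\sum_qa_{pq}Z^q$ and $\phi=\sum_pH^p\phi_p$, so that $a=\phi(H^h)$. Lagrange interpolation gives constants $\lambda_v$ with $a^2=\sum_{v=0}^{2h-2}\lambda_v\phi(v)^2$.

Store each number $\phi_p(v)$ in $O(d/h^2)$ hidden bits. For each $p$, one table checks the numbers $\phi_p(v)$ against the digits $a_{pq}$. For each $v$, one table reads $\phi_0(v),\dots,\phi_{h-1}(v)$ and returns $4^{-\lambda_v\phi(v)^2}$. A last table gives the sign. There are $O(h)$ tables, each reading $O(d/h)$ bits.
\end{proof}

Let $\Par(e)$ be the set of partitions of the integer $e\ge0$. It is classical that $\log|\Par(e)|\le3\sqrt e$.

\begin{lem}[{\cite[Lemma 3.1]{Fr}}]\label{sep}
Let $e_0,e_1\ge0$ and $e=e_0+e_1$. For $p,p'\in\Par(e_0)$ and $q,q'\in\Par(e_1)$ we have
$$\mathbf 1[p=p']\,\mathbf 1[q=q']=\sum_{s=0}^{2e}\Psi_s(p,q,p',q'),$$
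where each $\Psi_s$ has both of the following forms, with rational-valued $U$ and $V$:
\begin{enumerate}
\item a sum of at most $(s+1)^2$ functions $\sum_{\omega\in\Par(s)}U(\omega,p,q)V(\omega,p',q')$;
\item a sum of at most $(2e-s+1)^2$ functions $\sum_{\omega\in\Par(2e-s)}U(\omega,p,q')V(\omega,p',q)$.
\end{enumerate}
\end{lem}

\begin{prop}[cf.\ {\cite[Sections 4 and 5]{Fr}}]\label{split}
Let $\mu=\mu(d)\to\infty$ be an integer, $r=2^\mu$ and $g=r^{2^\mu}$, with $g\le h$. Suppose some bits are placed in $g$ bins, and a list of pairs of bits is given such that each bin meets $O(d/g)$ pairs. Then the indicator function of the condition that the two bits of every pair agree equals
$$\sum_{\tau=1}^{2^\mu}\ \sum_{\pi\in\Pi_\tau}\ \prod_{\rho=1}^r\Phi_{\pi,\rho},\qquad |\Pi_\tau|\le2^{o(d)}.$$
Here each $\tau$ determines a partition of the bins into $r$ equal parts, and for $\pi\in\Pi_\tau$ the function $\Phi_{\pi,\rho}$ depends only on the bits in part $\rho$. For each $\pi$, the functions $\Phi_{\pi,1},\dots,\Phi_{\pi,r}$ are computed by networks of total size $O(d)$ and width $o(d)$.
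\end{prop}

\begin{proof}
Regard each pair as a directed wire, which asserts that the labels at its two ends agree. Spread the wires from any bin to any other evenly over all $g$ intermediate bins, replacing each wire by two wires through a new hidden bit. Now every ordered pair of bins, equal or not, is joined by at most $\lambda=O(d/g^2)$ wires. Merge these into one wire labelled by strings of $\lambda$ bits. Encode such a string as an element of $\Par((\lambda+1)^2)$ by taking a subset of $\{2,\dots,\lambda+1\}$ and adding parts equal to $1$.

A wire with labels in $\Par(e)$ has \emph{weight} $e$. The label at each of its ends is stored in $O(1+\sqrt e)$ hidden bits, in the bin of that end. The initial labels are tied to the old bits by tables. Add a wire of weight $0$ for every ordered pair of bins. We have $2g^2$ wires of total weight $W=O(d^2/g^2)$.

We now perform $\mu$ rounds. At the start of a round there are $k^2$ bins, with $k$ even, and the same even number $\nu$ of wires for each ordered pair. Arrange the bins in a fixed way in a $k\times k$ grid. Declare half of the wires of each ordered pair to be of the first kind and half of the second. Match the wires $(i,j)\to(i',j')$ of the first kind with the wires $(i,j')\to(i',j)$ of the second. Apply Lemma \ref{sep} to each matched couple and expand the product.

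In any resulting term, the sum of the numbers $s$ and the sum of the numbers $2e-s$ add up to at most $2W$. If the first sum is at most $W$, use the first form for every couple and merge each row of the grid into one bin. Otherwise, use the second form and merge each column. After expanding the sums in Lemma \ref{sep} other than the one over $\omega$, each couple has become two tables $U,V$, each inside one new bin, joined by a wire labelled $\omega$. There are now $k$ bins and $\nu k^2/2$ wires for each ordered pair. The number of wires has been halved, and the total weight is still at most $W$.

After $\mu$ rounds there are $r$ bins. The partition obtained depends only on the sequence $\tau$ of choices between rows and columns. The expansions have produced at most $(2W+1)^{O(g^2)}=2^{o(d)}$ terms. In each, we also expand the sum over the labels of the remaining $2^{1-\mu}g^2$ wires. By the Cauchy--Schwarz inequality there are at most $\exp(3\sqrt{2^{1-\mu}g^2W})=2^{o(d)}$ labellings. Every term is now a product of $r$ networks, one in each part.

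Each table reads $O(\sqrt W)=O(d/g)$ bits. The tables of round $j$ have total size $O(2^{-j}g^2+\sqrt{2^{-j}g^2W})$, and the sum over $j$ is $O(d)$.
\end{proof}

\subsection{Permutations and a polynomial identity}

We need exponentially many permutations that look independent and that one small network can apply.

\begin{lem}\label{perm}
Given $K\in\N$ and $\eta>0$, there is $\kappa>0$ such that, for $d$ large, there are permutations $\sigma_w$ of $[d]$, indexed by $w\in\{0,1\}^{\lfloor\kappa d\rfloor}$, with the following properties.
\begin{enumerate}
\item Let $k\le K$, let $w_1,\dots,w_k$ be distinct, and let $A_1,\dots,A_k\subset\Z/h$. The proportion of $i\in[d]$ with $\sigma_{w_s}(i)\bmod h\in A_s$ for all $s$ differs from $\prod_s(|A_s|/h)$ by at most $\eta$.
\item There is a string $\xi(w)$ of $O(d)$ bits such that the condition $\xi=\xi(w)$ is imposed by tables of total size $O(d)$ and width $o(d)$. For fixed $\beta$, tables with the same bounds, reading $\xi(w)$ and strings $a_i,a_i'$ of $\beta$ bits, impose the condition that $a'_{\sigma_w(i)}=a_i$ for all $i$.
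\end{enumerate}
\end{lem}

\begin{proof}
Cut $w$ into $h$ pieces of nearly equal length. Encode each piece by a Reed--Solomon code of length $h$ and dimension $\lceil2\kappa h\rceil$ over the field with $2^{\lceil d/h^2\rceil}$ elements. Let $\xi_j(w)$ consist of the $j$-th symbols of the $h$ codewords, and let $\xi=(\xi_1,\dots,\xi_h)$. If $w\ne w'$, then $\xi_j(w)=\xi_j(w')$ for at most $2\kappa h$ indices $j$.

Cut $[d]$ into intervals $Y_1,\dots,Y_h$ of nearly equal length. For each $j$ and each possible value of $\xi_j$, choose an independent uniform permutation of $Y_j$. Let $\sigma_w$ act on $Y_j$ by the permutation assigned to $\xi_j(w)$. Property 2 holds with one table for each codeword and one for each interval.

Fix the data in property 1. For all but $K^2\kappa h$ indices $j$, the restrictions of $\sigma_{w_1},\dots,\sigma_{w_k}$ to $Y_j$ are independent. So the expected proportion is within $K^2\kappa+o(1)$ of the stated product. The number of $i$ being counted depends on independent permutations of total length at most $Kd$, and a transposition in one of them changes it by at most $2$. Exposing their values one at a time, Azuma's inequality \cite{McD} shows that the proportion deviates from its mean by $\eta/2$ with probability at most $2e^{-c_0\eta^2d/K}$, where $c_0>0$ is absolute. There are $2^{K\kappa d+o(d)}$ choices of data, so a union bound finishes the proof when $\kappa$ is small.
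\end{proof}

\begin{lem}\label{third}
Let $J$ be a positive multiple of $3$, let $g_1,\dots,g_J$ be variables and let $s=g_1+\dots+g_J$. Then $g_1\cdots g_J$ is a linear combination of terms $s^ig^e$, where $i+|e|=J$ and the monomial $g^e$ involves exactly $2J/3$ variables. In particular $i\le J/3$.
\end{lem}

\begin{proof}
Let $g^e$ have degree at most $J$ and involve more than $2J/3$ variables. It suffices to rewrite it, preserving the total degree in $s$ and the $g_j$, with terms involving exactly one $g_j$ fewer.

Let $n_0,n_1,n_2$ count the exponents equal to $0$, equal to $1$, and at least $2$. From $n_1+2n_2\le J=n_0+n_1+n_2$ we get $n_2\le n_0<J/3$, hence $n_1>n_0$. Let $V=\{j:e_j\le1\}$. The inclusion matrix between the $(n_1-1)$-subsets and the $n_1$-subsets of $V$ has full rank \cite{Go}. Since $|V|<2n_1$, this rank is $\binom{|V|}{n_1}$. So there is a multilinear form $U$ of degree $n_1-1$ in the $g_j$, $j\in V$, with
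$$U\sum_{j\in V}g_j=\prod_{e_j=1}g_j+U',$$
where every monomial of $U'$ contains a square and involves $n_1-1$ of these variables. Therefore
$$\prod_{e_j=1}g_j=Us-U\sum_{j\notin V}g_j-U'.$$
After multiplication by $\prod_{j\notin V}g_j^{e_j}$, every term on the right involves exactly $n_1+n_2-1$ of the $g_j$.
\end{proof}

\section{On tame polynomials}

Proposition \ref{split} writes a tame polynomial as a sum of products, but many of these divide the variables in the same way. We will merge all such products into one. The errors made in merging will be tame polynomials in fewer variables.

Fix $J\ge2$, $K$, $\eta$ and $\beta$, take $\kappa$ and $\sigma_w$ from Lemma \ref{perm}, and put $\theta=J^{-J}/2$. A \emph{name} is a string of $\lfloor\kappa d/3\rfloor$ bits.

\begin{lem}\label{merge}
Let $X$ belong to a tame family with exponents less than $2^\beta$. Let $M\subset[d]$ satisfy $|M|=\Omega(d)$ and $\beta|M|\le\kappa d/3$. Choose a name. For $u\in\{0,\dots,2^\beta-1\}^M$, let $w(u)$ be the name followed by the bits of $u$ and by zeros. Then
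$$X=\sum_u\sum_\tau\prod_{j=1}^JG_{u,\tau,j}+\sum_kX_k,$$
where $\tau$ and $k$ take $2^{o(d)}$ values and the following hold.
\begin{enumerate}
\item There are maps $c_\tau:\Z/h\to[J]$ such that, for any $l\le K$ distinct indices $\tau$, the corresponding maps take any prescribed values on a proportion of $\Z/h$ within $\eta$ of $J^{-l}$.
\item $G_{u,\tau,j}$ is a sum of $2^{o(d)}$ tame polynomials. Their degree in each variable is at most that of $X$, and they involve only variables $t_i$ with $i\in M$ or $c_\tau(\sigma_{w(u)}(i))=j$.
\item The $X_k$ are tame. The degree of $X_k$ in $t_i$ is at most that of $X$ if $i\notin M$, and at most $J$ times that of $X$ if $i\in M$. At least $\theta|M|$ of the variables $t_i$, $i\in M$, do not occur in $X_k$.
\end{enumerate}
\end{lem}

\begin{proof}
We proceed in three steps.

\emph{Step 1.} Let $D_i=\deg_{t_i}X$ and write $X=\sum_ut^uX^{(u)}$, where $X^{(u)}$ involves only variables outside $M$. We consider only those $u$ with $u_i\le D_i$ for all $i\in M$; for the others we put $G_{u,\tau,j}=0$.

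Take the network for the coefficient of $t^a$ in $X$, so that $u=(a_i)_{i\in M}$. Add strings $a_1',\dots,a_d'$ and the tables of Lemma \ref{perm} that impose $a'_{\sigma(i)}=a_i$, where $\sigma=\sigma_{w(u)}$. We call the bits of $u$ and of $\xi(w(u))$ \emph{control bits}. They are constants once $u$ is fixed.

Give each table its own copy of every other bit that it reads. Make one more copy $\hat a_p$ of each string $a_p'$. Join the copies of each bit in a path by pairs. Choose $\mu\to\infty$ so slowly that the number $g$ of Proposition \ref{split} is at most $h$ and the width is at most $d/g$. Then $g$ divides $h$. Distribute the tables, with their copies, among $g$ bins indexed by $\Z/g$, with total size $O(d/g)$ in each bin. Place $\hat a_p$ in bin $p\bmod g$. None of this depends on $u$.

For fixed $u$, the polynomial $X^{(u)}$ is the sum, over the values of all copies, of the product of the tables, the indicator that all pairs agree, and
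$$\prod_{i\notin M}t_i^{\hat a_{\sigma(i)}}\,\mathbf 1[\hat a_{\sigma(i)}\le D_i].$$
Replace the indicator that all pairs agree by its expression in Proposition \ref{split}. Each term then factors over the $r$ parts.

For each $\tau$, colour the $r$ parts with colours in $[J]$, independently and uniformly. This defines $c_\tau$ on $\Z/g$, hence on $\Z/h$. A proportion as in item 1 has mean $J^{-l}$, and recolouring one part changes it by at most $1/r$. By the bounded differences inequality \cite{McD}, it deviates by more than $\eta$ with probability at most $2e^{-2\eta^2r/K}$. There are $O(r^K)$ conditions, so some colouring satisfies item 1. Multiplying the factors of each colour, we get
$$X^{(u)}=\sum_\tau\sum_{\pi\in\Pi_\tau}\prod_{j=1}^JA_{u,\pi,j}.$$
The polynomials $A_{u,\pi,j}$ are tame and have degree at most $D_i$ in $t_i$. They involve only variables with $i\notin M$ and $c_\tau(\sigma(i))=j$.

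\emph{Step 2.} For each $\pi$ choose a map $\varphi_\pi:M\to[J]$, not depending on $u$, and define
$$G_{u,\tau,j}=\sum_{\pi\in\Pi_\tau}A_{u,\pi,j}\prod_{i\in M,\ \varphi_\pi(i)=j}t_i^{u_i}.$$
Item 2 holds. The polynomial $\sum_u\prod_jG_{u,\tau,j}$ is the sum, over $(\pi_1,\dots,\pi_J)\in\Pi_\tau^J$, of
\begin{equation}\label{hybrid}
\sum_u\ \prod_{j=1}^JA_{u,\pi_j,j}\ \prod_{i\in M}t_i^{\nu_iu_i},\qquad\text{where }\nu_i=|\{j:\varphi_{\pi_j}(i)=j\}|.
\end{equation}
For a constant tuple all $\nu_i$ equal $1$. So the constant tuples, over all $\tau$, add up to $X$. Let the $X_k$ be the negatives of the polynomials \eqref{hybrid} for the non-constant tuples. There are $2^{o(d)}$ of them, and their degrees are as claimed.

Choose the values $\varphi_\pi(i)$ independently and uniformly. In a non-constant tuple, each $\pi$ occupies a proper subset of the positions. Hence $\nu_i=0$ with probability at least $J^{-J}$, independently for different $i$. By Chernoff's bound, at least $\theta|M|$ of the $\nu_i$ vanish, except with probability $e^{-\Omega(d)}$. Some choice therefore works for all non-constant tuples.

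\emph{Step 3.} It remains to see that \eqref{hybrid}, including the sum over $u$, is tame. Take as hidden bits the control bits and all the copies. Use the following tables:
\begin{itemize}
\item those that check $\xi(w(u))$ against $u$;
\item those placed in the bins in Step 1;
\item the networks of the functions $\Phi_{\pi_j,\rho}$, for every $j$ and every part $\rho$ of colour $j$;
\item a second set of permutation tables, defining hidden strings $a_i''=\hat a_{\sigma(i)}$;
\item one table for each $i$, requiring that the input exponent of $t_i$ be $a_i''$, with $a_i''\le D_i$, if $i\notin M$, and be $\nu_iu_i$, with $u_i\le D_i$, if $i\in M$.
\end{itemize}
This network computes the coefficients of \eqref{hybrid}. It has size $O(d)$ and width $o(d)$.
\end{proof}

We call each product $\p=\prod_jG_{u,\tau,j}$ a \emph{split product}. Its factors $G_{\p,j}=G_{u,\tau,j}$ are its \emph{blocks}. We put $M_\p=M$, $J_\p=J$ and $c_\p(i)=c_\tau(\sigma_{w(u)}(i))$. Split products with different indices, or from different applications of the lemma, are regarded as distinct.

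Suppose Lemma \ref{merge} is applied several times, possibly with different values of $J$, and always with a new name. Then, for $k\le K$ distinct split products $\p_1,\dots,\p_k$ and any colours $j_s\in[J_{\p_s}]$,
\begin{equation}\label{indep}
\left|\frac{|\{i\in[d]:c_{\p_s}(i)=j_s\text{ for all }s\}|}{d}-\prod_s\frac1{J_{\p_s}}\right|\le(K+1)\eta.
\end{equation}
To see this, group the split products by their strings $w(u)$. Those in one group come from one application and have different $\tau$. Apply item 1 of Lemma \ref{merge} within each group, and Lemma \ref{perm} across the groups.

\begin{prop}\label{cascade}
Fix $\alpha,\delta\in(0,1)$ with $\beta\delta\le\kappa/3$, and let $C_J=J^{\lceil\theta^{-1}\log(1/\alpha)\rceil}$. Let $X$ be tame, of degree at most $\Delta$ in each variable, with $C_J\Delta<2^\beta$. Using $2^{o(d)}$ names, we can write $X$ as a sum of
\begin{itemize}
\item at most $2^{\beta\delta d+o(d)}$ split products $\p$, each with $|M_\p|\le\delta d$, and
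\item \emph{remainders}, each involving at most $\alpha d$ variables.
\end{itemize}
The remainders and the tame summands of the blocks involve only variables of $X$, with exponents at most $C_J\Delta$.
\end{prop}

\begin{proof}
Cut $[d]$ into intervals of length between $\delta d/3$ and $\delta d$. If more than a fraction $\alpha$ of the variables of some interval occur in $X$, apply Lemma \ref{merge} with $M$ the set of those that occur, and treat each $X_k$ in the same way. If there is no such interval, $X$ is a remainder.

Each application removes a fraction $\theta$ of the variables left in its interval. So, along any branch of the recursion, an interval is used at most $\lceil\theta^{-1}\log(1/\alpha)\rceil$ times. This gives the bound on the exponents. It also bounds the depth of the recursion independently of $d$. Hence all polynomials treated form a tame family, and there are $2^{o(d)}$ of them.
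\end{proof}

It will matter that $C_J$ does not depend on $\delta$.

\section{On the substitution of one sparse polynomial into another}

\begin{proof}[Proof of Theorem \ref{transfer}]
We first choose the constants and build a tree of families of tame polynomials. We then show that the polynomials at its leaves involve few variables. Finally, we express the $F_v$ with boundedly many new unknowns, and reduce these to one.

\medskip
\emph{Step 1: the constants.} Put $\lambda=\alpha/2$ and $\psi=\frac13e^{2\lambda/3}+\frac23e^{-\lambda/3}$. By strict convexity, $\psi>1$. Choose $S\in\N$ with $S(\psi-1)\ge2/\alpha$.

We build a finite list of sequences of sets, called \emph{classes}, starting with the empty sequence $\gamma_1$. Go through the list in order. If the class $\gamma_l$ has length less than $S$, choose a multiple $J_l$ of $3$, subject to
$$J_1\ge1/\alpha,\qquad J_l\ge SJ_{l-1}/\alpha\quad(l\ge2).$$
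Then append to the list all sequences $(\gamma_l,I)$ with $I\subset[J_l]$ and $|I|=2J_l/3$. The classes of length less than $S$ form an initial segment $\gamma_1,\dots,\gamma_L$. Put
$$K=(J_L+1)^S,\qquad\Lambda_0=(J_LC_{J_L})^S,\qquad\Lambda=(1+SJ_L)\Lambda_0.$$
Choose $\eta$ with $J_L^K(K+1)\eta\le\alpha/2$, and take $\kappa$ from Lemma \ref{perm}. All these constants depend only on $\alpha$. Given $b$, choose $\beta$ with $2^\beta>\Lambda b$, and then $\delta>0$ with
$$K\beta\delta<\kappa/3,\qquad K\delta\le\alpha/2.$$

\medskip
\emph{Step 2: the families.} We attach a finite indexed family $\X_\gamma$ of tame polynomials to every class $\gamma$. The family $\X_{\gamma_1}$ consists of the $F_v$.

Suppose $\X_{\gamma_l}$ is defined and $l\le L$. Apply Proposition \ref{cascade} with $J=J_l$ to each of its members, always with new names. We say that the resulting split products have class $\gamma_l$, and that the \emph{origin} of each is the member from which it came. Order all the split products of class $\gamma_l$ in any way.

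Let $\p$ have class $\gamma_l$. Consider all products of at most $J_l$ blocks of the form
\begin{equation}\label{child}
\prod_{j\in I}G_{\p,j}^{e_j}\cdot G_{\p_1,j_1}\cdots G_{\p_k,j_k},\qquad |I|=2J_l/3,\quad e_j\ge1,\quad 0\le k\le J_l/3,
\end{equation}
where $\p_1,\dots,\p_k$ have class $\gamma_l$ and come \emph{before} $\p$. Expand the blocks into their tame summands. The resulting terms are the members of $\X_{(\gamma_l,I)}$. For such a member, we call $\p$ its \emph{own} split product and $G_{\p_1,j_1},\dots,G_{\p_k,j_k}$ its \emph{borrowed} blocks.

The construction has bounded depth, so all these polynomials form a tame family. All exponents that occur are at most $\Lambda_0b$. Moreover,
$$\log_2|\X_{(\gamma_l,I)}|\le J_L\bigl(\log_2|\X_{\gamma_l}|+\beta\delta d\bigr)+o(d).$$
So every family has at most $2^{K\beta\delta d+o(d)}$ members. Since $K\beta\delta<\kappa/3$, the names do not run out, and \eqref{indep} holds. In particular, a block of class $\gamma_l$ involves at most
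\begin{equation}\label{block}
\bigl(1/J_l+(K+1)\eta+\delta\bigr)d\le2d/J_l
\end{equation}
variables.

\medskip
\emph{Step 3: if $\gamma=(I_1,\dots,I_S)$, every $X\in\X_\gamma$ involves at most $3\alpha d$ variables.} The \emph{history} of $X$ consists of the split products occurring in its expression \eqref{child}, together with the histories of their origins. The $F_v$ have empty history. So the history of $X$ has at most $J_L+\dots+J_L^S\le K$ elements.

Give a colour $\chi_\p\in[J_\p]$ to each $\p$ in the history. Define sets $\A_s\subset\X_{(I_1,\dots,I_s)}$ by descending induction, starting from $\A_S=\{X\}$. A split product $\p$ of class $(I_1,\dots,I_s)$ is \emph{hit} if one of the following holds:
\begin{itemize}
\item $\p$ is the own split product of a member of $\A_{s+1}$, and $\chi_\p\in I_{s+1}$;
\item $G_{\p,\chi_\p}$ is a borrowed block of a member of $\A_{s+1}$.
\end{itemize}
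Let $\A_s$ be the set of origins of the split products that are hit.

Suppose $t_i$ occurs in $X$ and $i$ lies in none of the sets $M_\p$ of the history. Take $\chi_\p=c_\p(i)$. If $t_i$ occurs in a summand of $G_{\p,j}$, then $j=\chi_\p$ and $t_i$ occurs in the origin of $\p$. By induction, every $\A_s$ contains a polynomial involving $t_i$, so $\A_0\ne\emptyset$.

The sets $M_\p$ cover at most $K\delta d\le\alpha d$ indices. There are at most $J_L^K$ colourings of the history. By \eqref{indep} and the choice of $\eta$, it therefore suffices to prove that
$$\Pr(\A_0\ne\emptyset)\le\alpha$$
when the colours are independent and uniform.

Put $k_s=|\A_s|$, and condition on $\A_{s+1}$. The colours of the split products of class $(I_1,\dots,I_s)$ are still independent and uniform. So the number $Z$ of them that are hit is a sum of independent Bernoulli variables. Each member of $\A_{s+1}$ contributes at most $2/3+1/3$ to its mean, so this mean is at most $k_{s+1}$.

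If $\A_{s+1}\ne\emptyset$, let $\p$ be the last of the own split products of its members. No member borrows a block from $\p$, because blocks are borrowed only from earlier split products. So $\p$ is hit exactly when $\chi_\p\in I_{s+1}$, which has probability $2/3$. Applying Jensen's inequality to the other summands of $Z$, and using $k_s\le Z$, we get
$$\mathbb E\bigl(e^{-\lambda k_s}\mid\A_{s+1}\bigr)\ge\Bigl(\tfrac13+\tfrac23e^{-\lambda}\Bigr)e^{-\lambda(k_{s+1}-2/3)}=\psi\,e^{-\lambda k_{s+1}}.$$
If $\A_{s+1}=\emptyset$, then $\A_s=\emptyset$.

Put $V_s=\mathbb E\,e^{-\lambda k_s}$ and $p_s=\Pr(k_s\ge1)$. We have shown that
$$V_s-V_{s+1}\ge(\psi-1)\bigl(V_{s+1}-1+p_{s+1}\bigr)\ge0.$$
Hence $1\ge V_s\ge V_S\ge1-\lambda$ for all $s$. Also $p_{s+1}\ge p_0$. Summing over $s$ gives $1\ge S(\psi-1)(p_0-\lambda)$, and so $p_0\le\alpha$.

\medskip
\emph{Step 4: one unknown for each class.} For $l\le L$, let $\p_1,\p_2,\dots$ now denote all the split products of class $\gamma_l$, in order, and put $G_k=\sum_jG_{\p_k,j}$. With a new unknown $y_l$ and a real number $z_l>0$, define
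$$\ell_l=\sum_kz_l^kG_k,\qquad s_k=z_l^{-k}\Bigl(y_l-\sum_{k'<k}z_l^{k'}G_{k'}\Bigr).$$
The value of $s_k$ at $y_l=\ell_l$ tends to $G_k$ as $z_l\to0$.

Apply Lemma \ref{third} to the blocks of $\p_k$, put $s_k$ in place of their sum $G_k$, and expand. Each term is a constant times a power of $y_l$ times a product \eqref{child}. Thus, for every $X\in\X_{\gamma_l}$, we obtain a linear combination of remainders and of terms $y_l^iX'$, with $i\le J_l$ and $X'$ in some $\X_{(\gamma_l,I)}$, whose value at $y_l=\ell_l$ tends to $X$ as $z_l\to0$. Only the coefficients of this combination depend on $z_l$.

Start from $F_v$. For $l=1,\dots,L$ in turn, replace each member of $\X_{\gamma_l}$ by its combination. The factors multiplying these members depend only on earlier unknowns and on numbers already chosen. So we can take $z_l$ small enough that the value at $y_1=\ell_1,\dots,y_l=\ell_l$ changes as little as we wish, for all $v$ at once.

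We obtain polynomials $\widetilde B_v(t,y_1,\dots,y_L)$ such that $\widetilde B_v(t,\ell_1,\dots,\ell_L)$ is as close as we wish to $F_v$. By Step 3 and the bound on the remainders, each of their monomials involves at most $3\alpha d$ variables $t_i$. It also involves at most $S$ unknowns $y_l$, each with exponent at most $J_l$.

\medskip
\emph{Step 5: a single unknown.} For $z>0$ put
$$\ell=\ell_L+z\ell_{L-1}+\dots+z^{L-1}\ell_1,\qquad Y_L=y,\qquad Y_l=(Y_{l+1}-\ell_{l+1})/z\quad(l<L),$$
and let $B_v(t,y)=\widetilde B_v(t,Y_1,\dots,Y_L)$. At $y=\ell$ we have $Y_l=\ell_l+O(z)$. This gives item 1 when $z$ is small.

Each $Y_l$ is a linear combination of $y$ and of the $\ell_{l'}$ with $l'>l$. Item 2 follows from the definition of $\Lambda$. For $l<L$ and $i\le J_l$, the bound \eqref{block} shows that a monomial of $Y_l^i$ involves at most $2dJ_l/J_{l+1}\le2\alpha d/S$ of the variables $t_1,\dots,t_d$. So a monomial of $B_v$ involves at most $3\alpha d+2\alpha d$ of them. A monomial of $\ell$ involves at most $2d/J_1\le2\alpha d$. This is item 3.
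\end{proof}

\section{On systems and hypersurfaces in $n$ variables}

\begin{proof}[Proof of Theorem \ref{systems}]
We may assume $\varepsilon<1$. Let $\alpha=\varepsilon/(12n)$ and take $\Lambda$ from Theorem \ref{transfer}. Choose powers of two $b$, $Q$ and $R$ with
$$b\ge\max\{\Lambda,2^{1/\alpha}\},\qquad Q>2n\Lambda,\qquad\frac{R-1}{R+n+\Lambda}\ge1-\varepsilon.$$
For a large integer $e$, put $d=ne$, $E=Qb^e$ and $N=RE^n$.

As in \cite{Fr}, we use the polynomial
$$T(x)=\sum_{a=0}^{N-1}(-1)^a4^{-a^2}x^a.$$
For $0\le j<N$ we have $T(16^j)=4^{j^2}\sum_a(-1)^a4^{-(a-j)^2}$. This has sign $(-1)^j$, since $2\sum_{k\ge1}4^{-k^2}<1$. So $T$ has $N-1$ simple positive roots.

Every integer $a$ with $0\le a<N$ has a unique expression
$$a=\sum_{k=1}^n\Bigl(b^ev_k+\sum_{i=1}^ea_{ki}b^{i-1}\Bigr)E^{k-1},$$
where $0\le a_{ki}<b$, $0\le v_k<Q$ for $k<n$, and $0\le v_n<RQ$. For each of the $RQ^n$ vectors $v$, define a polynomial in $d$ variables $t_{ki}$ by
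$$F_v=\sum_{(a_{ki})}(-1)^a4^{-a^2}\prod_{k,i}t_{ki}^{a_{ki}}.$$
The binary digits of $a$ are those of the $a_{ki}$ and of the $v_k$. So the $F_v$ are tame by Lemma \ref{square}. Let $\ell$ and $B_v$ be given by Theorem \ref{transfer}.

Substitute $t_{ki}=x_k^{b^{i-1}}$ in all these polynomials, keeping their names. The system
$$x_{k+1}=x_k^E\quad(1\le k<n),\qquad\sum_vx^{b^ev}F_v(x)=0$$
reduces to $T(x_1)=0$, and so has $N-1$ non-degenerate positive solutions. These persist under small changes of the coefficients in bounded degree. Hence we can choose $\ell$ and $B_v$ so that they persist when $F_v(x)$ is replaced by $B_v(x,\ell(x))$. They still persist when the first equation is then replaced by $x_2=x_1^E+\zeta\ell(x)$, with $\zeta>0$ small. Define
\begin{align*}
f_1&=x_2-x_1^E-\zeta\ell(x),\\
f_k&=x_{k+1}-x_k^E\qquad(1<k<n),\\
f_n&=\sum_vx^{b^ev}B_v\Bigl(x,\frac{x_2-x_1^E}{\zeta}\Bigr).
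\end{align*}
The polynomial $f_n$ differs from $\sum_vx^{b^ev}B_v(x,\ell(x))$ by a multiple of $f_1$. So $f_1,\dots,f_n$ have at least $N-1$ non-degenerate common zeros in $\R^n_+$.

The total degree in $x$ of $\ell(x)$ and of $B_v(x,y)$ is at most $2n\Lambda b^e<E$. Therefore $\deg f_k=E$ for $k<n$, and $\deg f_n\le(R+n+\Lambda)E$. It follows that
$$N-1\ge(R-1)E^n\ge(1-\varepsilon)\deg f_1\cdots\deg f_n.$$
B\'ezout's theorem gives $\deg f_n\ge(R-1)E\ge E$.

By items 2 and 3 of Theorem \ref{transfer}, the number of monomials in $t$ that can occur in $\ell$ or $B_v$ is at most
$$2^d(\Lambda b)^{5\alpha d}\le b^{11\alpha d}\le E^{11\varepsilon/12}.$$
The number of vectors $v$ and the degree in $y$ are bounded, so the system has $O(E^{11\varepsilon/12})$ monomials. Given a large $D$, take the largest $e$ with $(R+n+\Lambda)E\le D$. The theorem follows with $c=1/(b(R+n+\Lambda))$.
\end{proof}

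\begin{proof}[Proof of Theorem \ref{hyper}]
Assume $\varepsilon<1$, and apply Theorem \ref{systems} with $\varepsilon/3$ and $\lfloor D/2\rfloor$. The polynomial $g=f_1^2+\dots+f_n^2$ has degree at most $D$ and at most $D^{2\varepsilon/3}$ monomials. It has at least $cD^n$ isolated zeros in $\R^n_+$, for some $c=c(n,\varepsilon)>0$.

Surround these zeros by disjoint closed balls in $\R^n_+$ with $g>0$ on their boundaries. Let $r>0$ be a regular value of $g$ smaller than the minimum of $g$ on these boundaries. The zero set of $g-r$ is smooth. It meets the interior of every ball and avoids their boundaries, so every ball contains one of its compact components.
\end{proof}

\begin{proof}[Proof of Corollary \ref{super}]
Given an integer $A\ge2$, apply Theorems \ref{systems} and \ref{hyper} with $\varepsilon=1/A$ and $D=m^A$. For large $m$, both $K'(n,m)$ and $P_{comp}(n,m)$ are at least $c(n,A)\,m^{An}$. Finally, regarding a polynomial in $n-1$ variables as one in $n$ variables makes every component non-compact. So $P_{non}(n,m)\ge P(n-1,m)$.
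\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} F.~Bihan, \emph{Polynomial systems with $\binom{n+k}{n}$ positive solutions}, arXiv:2612.02674.

\bibitem{BHT} F.~Bihan, T.~Humbert and S.~Tavenas, \emph{New bounds for the number of connected components of fewnomial hypersurfaces}, arXiv:2208.04590.

\bibitem{BS} F.~Bihan and F.~Sottile, \emph{New fewnomial upper bounds from Gale dual polynomial systems}, Moscow Math. J. 7 (2007), 387--407.

\bibitem{Fr} D.~Frijio, \emph{A disproof of the $\tau$-conjecture for Newton polygons}, arXiv:2612.49731.

\bibitem{Go} D.~H.~Gottlieb, \emph{A certain class of incidence matrices}, Proc. Amer. Math. Soc. 17 (1966), 1233--1237.

\bibitem{Kh} A.~G.~Khovanskii, \emph{Fewnomials}, Translations of Mathematical Monographs 88, American Mathematical Society, 1991.

\bibitem{KPT} P.~Koiran, N.~Portier and S.~Tavenas, \emph{On the intersection of a sparse curve and a low-degree curve: a polynomial version of the lost theorem}, arXiv:1310.2447.

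\bibitem{LRW} T.-Y.~Li, J.~M.~Rojas and X.~Wang, \emph{Counting real connected components of trinomial curve intersections and $m$-nomial hypersurfaces}, Discrete Comput. Geom. 30 (2003), 379--414.

\bibitem{McD} C.~McDiarmid, \emph{On the method of bounded differences}, in: Surveys in Combinatorics 1989, Cambridge University Press, 148--188.

\bibitem{Mi} J.~Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964), 275--280.

\bibitem{Pe} D.~Perrucci, \emph{Some bounds for the number of components of real zero sets of sparse polynomials}, arXiv:math/0311191.

\bibitem{WW} M.~Wang and J.~Wang, \emph{Positive roots of fewnomial systems: unified lower and upper bounds, and a sharp bivariate five-monomial bound}, arXiv:2612.11382.

\end{thebibliography}

\end{document}
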